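\documentclass[oneside]{amsart}
\usepackage{amscd,amssymb}
\advance\textwidth by 1.0in
\advance\oddsidemargin by -0.5in
\advance\evensidemargin by -0.5in

\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\cqd}{\ \hfill\rule[-1mm]{2mm}{2mm}\medskip}
\newcommand{\pf}{\noindent{\it Proof}: }
\newcommand{\bx}[1]{\fbox{\begin{minipage}{3.2cm}\begin{center}#1\end{center}\end{minipage}}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{example}{Example}

\begin{document}

\title{Extactic Ideals and a Polynomial Bound in Mordell's Problem over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a non--constant curve of genus $\gamma\ge2$ over $\C(t)$, with $s$ places of bad reduction, has at most $(\gamma s)^c$ rational points, where $c$ is an absolute constant. Earlier bounds grow at least exponentially with $s$. The result is deduced from a count of rational and elliptic curves on surfaces of general type, carried out with extactic ideals.
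\end{abstract}

\section{Introduction}

The subject of this paper is the number of rational points of a curve $X$ of genus $\gamma\ge2$ over a complex function field. Manin \cite{Ma} and Grauert \cite{Gr} proved that this number is finite when $X$ is not isotrivial. Parshin \cite{Pa} and Arakelov \cite{Ar} then bounded the heights of the points in terms of $\gamma$, the genus $q$ of the base and the number $s$ of places of bad reduction.

Much less is known about how many points there are. Caporaso \cite{Ca} showed that their number is bounded in terms of $\gamma$, $q$ and $s$, and Heier \cite{He} made the bound explicit. Another line of work gives bounds in terms of the Mordell--Weil rank $r$ of the Jacobian. It starts with the differential methods of Buium \cite{Bu} and leads to estimates of the form $c(\gamma)^{r+1}$, see \cite{Y}. The rank is in general only bounded linearly in $s$, so all the estimates known to us are at least exponential in $s$. On the other hand, the geometric version of the uniformity conjecture of Caporaso, Harris and Mazur \cite{CHM,Ca} predicts no growth in $s$ at all. Uniformity has recently been obtained for torsion points of abelian varieties \cite{LY}.

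Here we show that the growth is at most polynomial. If $X$ is a non--constant curve over $\C(t)$, then
\[
\# X(\C(t))\le(\gamma s)^c ,
\]
where the exponent $c$ is absolute. A similar estimate holds over every base (Theorem \ref{mordell}). In elementary terms, an equation $f(t,y,z)=0$ of degree $d$ that defines a non--constant curve of genus at least two has at most $d^c$ solutions in rational functions of $t$. There are such equations with $(d-1)^2$ solutions, so this settles the type of growth in $d$. We do not prove the uniformity conjecture.

Rational points are sections of a fibred surface, and the question belongs to the study of curves of small genus on a minimal surface $S$ of general type. When $c_1^2>c_2$, Bogomolov \cite{Bo1} showed that the rational and elliptic curves solve a first order differential equation, and deduced their finiteness from the theorem of Darboux and Jouanolou \cite{J}. For arbitrary $S$, Green and Griffiths \cite{GG} found an equation of higher order, for which no such theorem is available. Finiteness remains open, although it is known for smooth curves \cite{LM}. We prove that $S$ always contains at most $(nK_S^2)^c$ rational or elliptic curves of canonical degree at most $n$ (Theorem \ref{main}).

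Our tool comes from Llibre and Pereira \cite{LP}, see also \cite{P}. They recognize the algebraic orbits of a vector field by their order of contact with curves of given degree, and they record this condition in the extactic curves and extactic ideals. Extactic divisors of first order equations were used in \cite{FP} to count lines on surfaces. We apply extactic ideals to the equation of Green and Griffiths. Noether's inequality allows the order of this equation to be the same for all surfaces. The curves to be counted thus become orbits of vector fields in a space of bounded dimension, where B\'ezout's theorem gives polynomial bounds. Counting by B\'ezout's theorem in jet spaces goes back to Buium \cite{Bu} and to Hrushovski and Pillay \cite{HP}, but there the dimension grows with the rank.

The argument runs along the following diagram.
\[
\begin{CD}
\bx{Jet differential of bounded order} @>\mbox{\tiny Proposition \ref{fields}}>> \bx{Vector fields in bounded dimension}\\
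@. @VV\mbox{\tiny Propositions \ref{ext} and \ref{count}}V\\
\bx{\bf Number of rational points} @<<\mbox{\tiny Theorem \ref{mordell}}< \bx{Number of curves of small genus}
\end{CD}
\]

\bigskip

Section \ref{prelim} collects the facts that we quote and adapts extactic ideals to several variables. Section \ref{equation} constructs the differential equation and the vector fields, and Section \ref{orbits} counts their orbits. The theorem on surfaces is proved in Section \ref{surfaces} and applied to rational points in Section \ref{points}. Some comments close the paper in Section \ref{final}.

\tableofcontents

\section{Preliminaries}\label{prelim}

\subsection{Surfaces of general type}

Until Section \ref{points}, $S$ is a minimal complex projective surface of general type, $K$ is its canonical class and $e$ is its topological Euler characteristic. Curves on $S$ are reduced and irreducible, and $g(C)$ is the geometric genus of $C$. The letter $c$ stands for an absolute constant, which may change from line to line. We use four known results.

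\begin{itemize}
\item[(S1)] (See \cite[Chapter VII]{BHPV}.) We have $K^2\ge1$, $\chi(\OO_S)\ge1$ and Noether's inequality $p_g\le K^2/2+2$. Hence $e\le5K^2+36\le41K^2$. The curves with $K\cdot C=0$ are the $(-2)$--curves, and their number is at most $h^{1,1}\le e+2p_g\le46K^2$.
\item[(S2)] (Bombieri \cite{Bom}.) The system $|5K|$ defines a birational morphism which embeds the canonical model of $S$, and $|jK|\ne\emptyset$ for $j\ge2$.
\item[(S3)] (Bogomolov \cite{Bo2}, see also \cite[\S14]{De}.) If $p\ge0$ and $j$ are integers with $p>2j$, then $H^0(S,\mathrm{Sym}^pT_S\otimes K^j)=0$.
\item[(S4)] (Miyaoka \cite{Mi}.) A smooth curve $C$ of genus $g$ satisfies $K\cdot C\le3e-K^2+4\max(g-1,0)$.
\end{itemize}

For $g\ge1$, statement (S4) is the logarithmic inequality $(K+C)^2\le3(e+2g-2)$. For $g=0$ it follows from the orbifold inequality for the surface obtained by contracting $C$.

The next fact is also classical.

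\begin{lemma}\label{rigid}
There are at most countably many curves $C\subset S$ with $K\cdot C>2g(C)-2$.
\end{lemma}

\pf Otherwise uncountably many of them have the same genus $g$ and lie in the same component of the Hilbert scheme. They are then Zariski dense in a subvariety of positive dimension, whose general member has genus $g$. Take a general one--parameter subfamily, normalize it and resolve its singularities. We get a fibred surface $S'$ and a dominant morphism $\phi:S'\to S$ that maps the general fibre $C'$ birationally onto a member $C$ of the family. Since $K_{S'}-\phi^*K$ is effective, $2g-2=K_{S'}\cdot C'\ge K\cdot C$. This is a contradiction. \cqd

\subsection{Jet differentials}

\begin{definition}\rm
A {\it jet differential} of order $m$ and weight $w$ is an operator $P$ on germs $f:(\C,0)\to S$ which, in local coordinates, is a polynomial in $f',\dots,f^{(m)}$ with holomorphic coefficients, homogeneous of degree $w$ when $f^{(j)}$ has degree $j$. These operators are the sections of a vector bundle $E_{m,w}$. We call $P$ {\it invariant} if $P(f\circ\varphi)=\varphi'(0)^wP(f)$ for every change of parameter $\varphi$.
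\end{definition}

By \cite{GG}, the bundle $E_{m,w}$ has a filtration with graded pieces
\[
G_l=\mathrm{Sym}^{l_1}\Omega^1_S\otimes\dots\otimes\mathrm{Sym}^{l_m}\Omega^1_S,\qquad l_1+2l_2+\dots+ml_m=w .
\]
We write $|l|=l_1+\dots+l_m$.

\subsection{Extactic ideals}

Let $V$ be a polynomial vector field of degree at most $\delta$ on $\C^k$, and let $a$ be a point with $V(a)\ne0$. Gabrielov's multiplicity estimate \cite{Ga} implies the following. A polynomial of degree at most $N$ either vanishes identically on the orbit through $a$, or vanishes at $a$ along this orbit to an order less than
\[
M=(4N+8k\delta)^{2k}.
\]

\begin{definition}\rm
Let $v=(v_1,\dots,v_\ell)$ be polynomials of degree at most $N$. The {\it extactic matrix} of $v$ is
\[
\M(v)=\big(V^i(v_j)\big)_{0\le i<M,\ 1\le j\le\ell},
\]
and the {\it extactic ideal} of $v$ is generated by its $\ell\times\ell$ minors.
\end{definition}

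For $k=2$ and a basis $v$ of the polynomials of degree at most $N$, this is a truncation of the extactic ideal of \cite{LP}.

\begin{proposition}\label{ext}
If $V(a)\ne0$, the kernel of $\M(v)$ at $a$ consists of the vectors $(b_j)$ such that $\sum b_jv_j$ vanishes on the orbit through $a$. All minors of $\M(v)$ have degree at most $\ell(N+M\delta)$.
\end{proposition}

\pf A vector $(b_j)$ is in the kernel exactly when $\sum b_jv_j$ vanishes to order at least $M$ along the orbit. Now apply Gabrielov's estimate. The second statement holds because $\deg V^i(v_j)\le N+i\delta$. \cqd

\section{A differential equation of bounded order}\label{equation}

\subsection{Existence}

The following proposition is the theorem of Green and Griffiths \cite{GG}. We go through the computation because we need its constants to be independent of $S$.

\begin{proposition}\label{jets}
There are absolute constants $m$ and $w$ with the following property. For every $S$ there is an integer $w'$, with $1\le w'\le w$, such that $E_{m,w'}\otimes K^{-1}$ has a nonzero invariant section.
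\end{proposition}

\pf Let $\alpha,\beta$ be the Chern roots of $\Omega^1_S$, so that $\alpha+\beta=K$ and $(\alpha-\beta)^2=K^2-4e$. The Chern roots of $G_l\otimes K^{-1}$ are
\[
(|l|/2-1)K+\xi(\alpha-\beta),
\]
where the numbers $\xi$ have mean $0$ and mean square $\sum_j l_j(l_j+2)/12$. By Riemann--Roch,
\[
\frac{\chi(G_l\otimes K^{-1})}{\prod_j(l_j+1)}=\frac{(|l|-2)(|l|-4)}{8}K^2+\frac{K^2-4e}{24}\sum_j l_j(l_j+2)+\chi(\OO_S).
\]
Summing over $l$ and using (S1), we get $\chi(E_{m,w}\otimes K^{-1})\ge K^2\,\Phi(m,w)$, where
\[
\Phi(m,w)=\sum_l\ \prod_j(l_j+1)\left(\frac{(|l|-2)(|l|-4)}{8}-7\sum_j l_j(l_j+2)\right)
\]
does not depend on $S$.

Fix $m$ and put $t_j=jl_j/w$. As $w\to\infty$, the sum $\Phi(m,w)$, divided by a suitable power of $w$, tends to a positive multiple of the mean value of
\[
\frac18\Big(\sum_j\frac{t_j}{j}\Big)^2-7\sum_j\frac{t_j^2}{j^2}
\]
on the simplex $\sum t_j=1$, for the density proportional to $t_1\cdots t_m$. For this density $t_j^2$ has mean $6\kappa$ and $t_it_j$ has mean $4\kappa$ if $i\ne j$, where $\kappa=1/(2m(2m+1))$. Put $H_1=\sum_{j\le m}1/j$ and $H_2=\sum_{j\le m}1/j^2<\pi^2/6$. The mean value above equals
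\[
\kappa\left(\frac{4H_1^2+2H_2}{8}-42H_2\right),
\]
which is positive if $H_1\ge12$. We fix such an $m$, and then an integer $w>4m$ with $\Phi(m,w)>0$.

By Serre duality, $H^2(G_l\otimes K^{-1})$ is dual to $H^0(G_l^*\otimes K^{\otimes2})$. By the Clebsch--Gordan rule, $G_l^*\otimes K^{\otimes2}$ is a direct sum of bundles $\mathrm{Sym}^pT_S\otimes K^j$ with $p-2j=|l|-4$. As $|l|\ge w/m>4$, these have no sections by (S3). Therefore $H^2(E_{m,w}\otimes K^{-1})=0$, and $h^0(E_{m,w}\otimes K^{-1})\ge\chi(E_{m,w}\otimes K^{-1})>0$.

Let $w'\le w$ be the least weight for which $E_{m,w'}\otimes K^{-1}$ has a nonzero section $P$. Then $w'\ge1$, because $H^0(K^{-1})=0$. If $\varphi'(0)=1$, the operator $f\mapsto P(f\circ\varphi)-P(f)$ is a sum of global sections of smaller weight, so it is zero. Together with the homogeneity of $P$, this shows that $P$ is invariant. \cqd

The constants $m$ and $w$ are fixed from now on.

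\begin{definition}\rm
A curve $C\subset S$ is {\it special} if $K\cdot C>w\,(2g(C)-2)$.
\end{definition}

All rational and elliptic curves are special, whatever their singularities. Every special curve satisfies $K\cdot C>2g(C)-2$.

\begin{corollary}\label{vanish}
The section $P$ of Proposition \ref{jets} vanishes on every special curve.
\end{corollary}

\pf Let $f:\tilde C\to S$ be the normalization of $C$. Since $P$ is invariant, $P(f)$ is a section of $K_{\tilde C}^{w'}\otimes f^*K^{-1}$. This line bundle has degree $w'(2g(C)-2)-K\cdot C<0$. \cqd

\subsection{The equation in affine coordinates}\label{model}

Fix a finite set $\CC$ of special curves with $K\cdot C>0$, and put $A=5K$. By (S2), a general projection of the $5$--canonical model is a birational morphism from $S$ onto a surface $\Sigma\subset\PP^3$ of degree $D=25K^2$. In general affine coordinates $\Sigma$ is given by $F(x,y,z)=0$. The set $U=\{F=0,\ F_z\ne0\}\subset\C^3$ is identified with an open subset of $S$. Since $\CC$ is finite, we may assume that:
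\begin{itemize}
\item[(i)] $(1:x:y)$ defines a morphism $S\to\PP^2$;
\item[(ii)] each $C\in\CC$ meets $U$, and $(x,y)$ maps it birationally onto a plane curve of degree $N=A\cdot C$, whose equation contains the monomial $y^N$.
\end{itemize}
On a curve where $x$ is not constant, we write $y_j$ for the function $d^jy/dx^j$.

\begin{proposition}\label{affine}
There is a polynomial $Q(x,y,z,y_1,\dots,y_m)$, not divisible by $F$, which vanishes on every curve of $\CC$. It has degree at most $D+8w$, and degree at most $w$ in $y_1,\dots,y_m$.
\end{proposition}

\pf The ramification divisor of $S\to\PP^2$ is $R\sim K+3A=16K$. Write $P$ as a polynomial in $x^{(i)},y^{(i)}$, $1\le i\le m$. Its coefficients are rational sections of $K^{-1}$, and we claim that their poles are bounded by $2wR$.

Near any point of $S$, take local coordinates $\zeta=(\zeta_1,\zeta_2)$ on $S$ and a standard chart $(u_1,u_2)$ of $\PP^2$. The chart is $(x,y)$, $(1/x,y/x)$ or $(x/y,1/y)$. In each case the derivatives of $u_1,u_2$ along a germ of curve are polynomials in $u_1,u_2$ and the $x^{(i)},y^{(i)}$. Let $J=\det(\partial u/\partial\zeta)$, which is a local equation of $R$. By induction on $j$, $J^{2j-1}\zeta^{(j)}$ is a polynomial in the derivatives of $u_1,u_2$ with holomorphic coefficients. The claim follows, since $P$ has weight at most $w$.

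The coefficients of $P$ are thus sections of $2wR-K\sim(32w-1)K$. Multiply $P$ by a nonzero section of $(3w+2)K$, which exists by (S2). The coefficients become sections of $K+7wA$. By adjunction, such a section has the form $G\,dx\wedge dy/F_z$, where $G$ is a polynomial of degree at most $D-4+7w$.

Now set $x'=1$, $x^{(i)}=0$ for $i\ge2$, and $y^{(i)}=y_i$. We obtain a polynomial $Q$ with the stated degrees. A general germ can be reparametrized by $x$, and $P$ is invariant and nonzero, so $Q$ is not divisible by $F$. It vanishes on the curves of $\CC$ by Corollary \ref{vanish}. \cqd

\subsection{The associated vector fields}

Let $Q^*(x,y,z,y_1,\dots,y_r)$ be a polynomial of degree at most $D+8w$, with $1\le r\le m$. On $\C^{r+3}$ we define
\begin{eqnarray*}
V_0&=&F_z\Big(\frac{\partial}{\partial x}+y_1\frac{\partial}{\partial y}+\sum_{j=1}^{r-1}y_{j+1}\frac{\partial}{\partial y_j}\Big)-(F_x+y_1F_y)\frac{\partial}{\partial z}\ ,\\
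V&=&\frac{\partial Q^*}{\partial y_r}\,V_0-V_0(Q^*)\,\frac{\partial}{\partial y_r}\ .
\end{eqnarray*}
The field $V$ has degree at most $\delta=2D+8w$. It satisfies $V(F)=V(Q^*)=0$ and $V(x)=F_z\,\partial Q^*/\partial y_r$. Put
\[
W=\{F=Q^*=0,\ V(x)\ne0\}\subset\C^{r+3}.
\]
The local orbits of $V$ in $W$ are precisely the lifts $(x,y,z,y_1,\dots,y_r)$ of the germs of curves in $U$, parametrized by $x$, along which $Q^*=0$ and $\partial Q^*/\partial y_r\ne0$. For $a\in W$ we denote by $\Gamma_a\subset U$ the germ whose lift passes through $a$.

\begin{definition}\rm
A curve $C\in\CC$ {\it belongs to} $V$ if $Q^*$ vanishes identically on $C$ and $\partial Q^*/\partial y_r$ does not.
\end{definition}

\begin{proposition}\label{fields}
There are at most $w$ vector fields of the above form such that all curves of $\CC$, with at most $D(D+8w)$ exceptions, belong to one of them.
\end{proposition}

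\pf Regard $Q$ as a polynomial in $y_1,\dots,y_m$, and discard the terms whose coefficients are divisible by $F$. Call the result $Q_0$. As long as $Q_i$ involves some $y_j$, let $Q_{i+1}=\partial Q_i/\partial y_r$, where $r$ is the largest such index. After at most $w$ steps we reach a polynomial in $x,y,z$ that is not divisible by $F$. By B\'ezout's theorem it vanishes on at most $D(D+8w)$ curves of $\CC$. For any other curve of $\CC$ there is an $i$ such that $Q_i$ vanishes on it and $Q_{i+1}$ does not. That curve belongs to the field defined by $Q^*=Q_i$. \cqd

\section{Counting the orbits}\label{orbits}

We fix one of these vector fields $V$, on $\C^k$ with $k=r+3\le m+3$, and an integer $N\ge1$. Let $\CC'$ be the set of curves $C\in\CC$ that belong to $V$ and have $A\cdot C=N$. Put
\[
\ell=\frac{(N+1)(N+2)}{2},\qquad M=(4N+8k\delta)^{2k},\qquad\Lambda=\ell\,(N+M\delta).
\]
For a general $x_0\in\C$, the lift of each $C\in\CC'$ contains a point $a_C\in W$ with $x=x_0$. Different curves give different points, because there is only one orbit through $a_C$.

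\subsection{Algebraic orbits}

For each pair $\lambda=(\lambda_1,\lambda_2)$ of linear forms in $x,y,z$, let $v_\lambda$ be the list of the $\ell$ monomials of degree at most $N$ in $\lambda_1,\lambda_2$. Let $T\subset\C^k$ be the common zero set of $x-x_0$, $F$, $Q^*$ and the extactic ideals of all the $v_\lambda$. By Proposition \ref{ext}, $T$ is defined by polynomials of degree at most $\Lambda$.

\begin{lemma}\label{alg}
A point $a\in W$ with $x=x_0$ lies in $T$ if, and only if, $\Gamma_a$ is contained in an irreducible algebraic curve $C_a\subset\Sigma$ of degree at most $N$. In particular $a_C\in T$ for all $C\in\CC'$.
\end{lemma}

\pf By Proposition \ref{ext}, $a\in T$ means that every projection $\lambda(\Gamma_a)$ lies in a plane curve of degree at most $N$. This is the case if $C_a$ exists.

Conversely, let $a\in T$. The projections $(x,y)$ and $(x,z)$ show that $y$ and $z$ are algebraic functions of $x$ on $\Gamma_a$. So $\Gamma_a$ lies in an irreducible algebraic curve. A general $\lambda$ maps this curve birationally onto a plane curve of the same degree, and that degree is therefore at most $N$. \cqd

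\subsection{The drop of the genus}

The set $T$ may have positive dimension, because the equation may have families of algebraic solutions. The special curves are singled out in such a family by a drop of the genus. The next lemma shows that this drop is detected by a polynomial of controlled degree.

\begin{lemma}\label{drop}
Let $Y\subset T$ be an irreducible variety of positive dimension containing at least one point $a_C$. There is a polynomial $\Theta$ of degree at most $7N^3\Lambda$ which vanishes at all the points $a_C$ lying in $Y$, but not identically on $Y$.
\end{lemma}

\pf Let $\M$ be the extactic matrix for $\lambda=(x,y)$. Its rank is at most $\ell-1$ on $Y$. At a point $a_C$ its kernel is spanned by the irreducible equation of the plane image of $C$, by (ii) and Proposition \ref{ext}.

Choose $\ell-1$ rows of $\M$ that are independent at one point $a_{C_0}\in Y$. Their signed maximal minors are the coefficients of a polynomial $G_a(x,y)$ of degree at most $N$, and these coefficients have degree at most $\Lambda$ in $a$. For every $a\in Y$ the polynomial $G_a$ lies in the kernel of $\M(a)$. Hence it vanishes on $\Gamma_a$ whenever $a\in Y\cap W$.

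Let $\rho_a(x)$ be the resultant of $G_a$ and $\partial G_a/\partial y$ with respect to $y$. It has degree at most $N^2$ in $x$ and at most $2N\Lambda$ in $a$, and it is nonzero at $a=a_{C_0}$. For $a\in Y$ we discard those leading terms of $\rho_a$ that vanish identically on $Y$. We define three polynomials in $a$:
\begin{itemize}
\item $\theta_1$ is the coefficient of $y^N$ in $G_a$;
\item $\theta_2$ is the leading coefficient of $\rho_a$;
\item $\theta_3$ is the first principal subresultant coefficient of $\rho_a$ and $d\rho_a/dx$ that does not vanish identically on $Y$, or $\theta_3=1$ if $\rho_a$ has degree zero.
\end{itemize}
Their degrees are at most $\Lambda$, $2N\Lambda$ and $4N^3\Lambda$. None of them vanishes identically on $Y$; for $\theta_1$ this follows from (ii) applied to $C_0$. Put $\Theta=\theta_1\theta_2\theta_3$ and $Y^\circ=Y\cap\{\Theta\ne0\}$.

The set $Y^\circ$ is connected. On it, $\rho_a$ has constant degree and a constant number of distinct roots, so these roots move continuously without colliding. Away from them, the curve $G_a=0$ is an unramified covering of the $x$--line with $N$ sheets. These coverings form a topologically locally trivial family over $Y^\circ$. Consequently, if one of the curves $G_a=0$ is irreducible, then all of them are irreducible, of degree $N$ and of the same geometric genus.

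Suppose that $a_C\in Y^\circ$ for some $C\in\CC'$. Then $G_{a_C}=0$ is the plane image of $C$. So, for every $a\in Y^\circ\cap W$, the curve $G_a=0$ is irreducible of degree $N$ and genus $g(C)$. It is the projection of the curve $C_a$ of Lemma \ref{alg}, which has degree at most $N$. Hence $C_a$ has degree exactly $N$, and the projection is birational. Viewing $C_a$ as a curve on $S$, we get
\[
g(C_a)=g(C),\qquad K\cdot C_a=N/5=K\cdot C>2g(C_a)-2 .
\]
The set $Y^\circ\cap W$ is a non--empty open subset of $Y$, so it is uncountable. The map $a\mapsto C_a$ has finite fibres, since a curve has finitely many branches over $x=x_0$. This contradicts Lemma \ref{rigid}. Therefore $\Theta(a_C)=0$ whenever $a_C\in Y$. \cqd

\begin{proposition}\label{count}
The set $\CC'$ has at most $(7N^3\Lambda)^k$ elements.
\end{proposition}

\pf Let $Y\subset\C^k$ be an irreducible variety of positive dimension containing some $a_C$. There is a hypersurface of degree at most $7N^3\Lambda$ that passes through all the points $a_C$ of $Y$ and does not contain $Y$. Indeed, if $Y\not\subset T$ we take one of the equations of $T$, and if $Y\subset T$ we take $\Theta$.

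Replace $Y$ by those components of its intersection with this hypersurface that contain some $a_C$. The dimension drops by one and, by B\'ezout's theorem, the sum of the degrees is multiplied by at most $7N^3\Lambda$. Starting from $Y=\C^k$, after $k$ rounds we are left with at most $(7N^3\Lambda)^k$ points. All the $a_C$ are among them. \cqd

\section{Curves of small genus}\label{surfaces}

\begin{theorem}({\bf Counting Theorem})\label{main}
There is an absolute constant $c$ such that the following statements hold for every minimal surface $S$ of general type.
\begin{itemize}
\item[(a)] For every $n\ge2$, there are at most $(nK^2)^c$ special curves with $K\cdot C\le n$. In particular, this bounds the number of curves of geometric genus $0$ or $1$ and canonical degree at most $n$.
\item[(b)] There are at most $(2K^2)^c$ smooth rational or smooth elliptic curves on $S$.
\end{itemize}
\end{theorem}

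\pf By (S1), at most $46K^2$ curves have $K\cdot C=0$. Let $\CC$ be any finite set of special curves with $0<K\cdot C\le n$, and make the construction of Subsection \ref{model}. Each curve of $\CC$ has degree $N=A\cdot C\le5n$. By Propositions \ref{fields} and \ref{count},
\[
\#\CC\le D(D+8w)+w\sum_{N\le5n}(7N^3\Lambda_N)^{m+3},
\]
where $D=25K^2$ and
\[
\Lambda_N=\frac{(N+1)(N+2)}{2}\Big(N+\delta\,\big(4N+8(m+3)\delta\big)^{2m+6}\Big),\qquad\delta=2D+8w .
\]
Since $m$ and $w$ are absolute constants, the right hand side is at most $(nK^2)^c$. The set $\CC$ was arbitrary, so (a) follows.

By (S4) and (S1), a smooth curve of genus $0$ or $1$ has $K\cdot C\le122K^2$. Statement (b) is then (a) with $n=122K^2$. \cqd

\begin{example}\rm
The Fermat surface of degree $d\ge5$ has $K^2=d(d-4)^2$ and contains $3d^2$ lines, which is more than $(K^2)^{2/3}$. So the power of $K^2$ in (b) cannot be replaced by a function of subpolynomial growth. \qed
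\end{example}

\section{Rational points}\label{points}

Let $B$ be a smooth complex projective curve of genus $q$, and let $X$ be a smooth projective geometrically connected curve of genus $\gamma\ge2$ over $\C(B)$. Let $\pi:S\to B$ be its relatively minimal model and $s$ the number of singular fibres. The rational points of $X$ are the sections of $\pi$. We put
\[
\omega=K_S-\pi^*K_B,\qquad h=\omega^2 .
\]
The class $\omega$ is nef, and $h=0$ only if $\pi$ is locally trivial \cite{Ar,Be}. Thus $h>0$ when $X$ is not isotrivial. For $B=\PP^1$ we have $h>0$ unless $X$ is {\it constant}, that is, unless $\pi$ is a product.

If $h>0$ and $\pi$ has a section $C$, Tan's height inequality \cite{T} gives
\begin{equation}\label{tan}
h\le h+\omega\cdot C\le(2\gamma-1)(2q-2+3s).
\end{equation}

\begin{theorem}\label{mordell}
There is an absolute constant $c$ such that the following statements hold.
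\begin{itemize}
\item[(a)] If $h>0$ and $h\ge8w\gamma^2(q-1)$, then $\#X(\C(B))\le(2h)^c$.
\item[(b)] If $B=\PP^1$ and $X$ is not constant, then $\#X(\C(t))\le(\gamma s)^c$.
\item[(c)] If $B$ is arbitrary and $X$ is not isotrivial, then
\[
\#X(\C(B))\le\max\big\{b(\gamma,q),\ (\gamma(q+s))^c\big\},
\]
where $b(\gamma,q)$ depends only on $\gamma$ and $q$.
\end{itemize}
\end{theorem}

\pf We begin with (a). If $q=0$, pull $\pi$ back by a double covering of $\PP^1$ branched at four general points. The new base is elliptic, $h$ is replaced by $2h$, and distinct sections stay distinct. So we may assume that $q\ge1$.

Then $K=\omega+\pi^*K_B$ is nef, and
\[
0<K^2=h+8(\gamma-1)(q-1)\le2h .
\]
Hence $S$ is a minimal surface of general type.

A section $C$ is a smooth curve of genus $q$ with $C^2=-\omega\cdot C$. The class $(2\gamma-2)C-\omega$ is orthogonal to a fibre, so its square is at most zero by the Hodge index theorem. This says that $h\le4\gamma(\gamma-1)\,\omega\cdot C$. Therefore
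\[
K\cdot C\ge\omega\cdot C>\frac{h}{4\gamma^2}\ge w\,(2q-2),
\]
and $C$ is special. By (S4) and (S1),
\[
K\cdot C\le122K^2+4(q-1)\le245h .
\]
Statement (a) now follows from Theorem \ref{main}(a) with $n=245h$.

Statement (b) follows from (a) and (\ref{tan}). The same is true of (c) when $h\ge8w\gamma^2(q-1)$.

In the remaining case $q\ge2$, and $K^2=h+8(\gamma-1)(q-1)$ is bounded in terms of $\gamma$ and $q$. So is $e$, by (S1). Each singular fibre contributes at least one to $e-4(\gamma-1)(q-1)$, so $s$ is bounded in terms of $\gamma$ and $q$ as well. By Caporaso's theorem \cite{Ca}, the number of rational points of a non--isotrivial curve is bounded in terms of $\gamma$, $q$ and $s$. This provides $b(\gamma,q)$. \cqd

\begin{corollary}\label{degree}
Let $f\in\C[t,y,z]$ have total degree $d$. Suppose that $f=0$ defines a geometrically irreducible curve over $\C(t)$ whose smooth projective model is non--constant and has genus at least two. Then $f(t,y,z)=0$ has at most $d^c$ solutions $(y,z)\in\C(t)^2$.
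\end{corollary}

\pf At most $d^2$ solutions are singular points of the plane curve. The others give distinct rational points of the smooth model $X$. The surface $S$ is birational to a surface of degree $d$ in $\PP^3$, so $p_g(S)\le\binom{d-1}{3}$. Also $\gamma\le\binom{d-1}{2}$. The relative Noether formula gives
\[
h\le12\big(\chi(\OO_S)+\gamma-1\big)\le12\big(p_g(S)+\gamma\big)\le2d^3 ,
\]
and we apply Theorem \ref{mordell}(a). \cqd

\begin{example}\rm
Take $f=f_0(y,z)+tf_1(y,z)$, where $f_0$ and $f_1$ are general polynomials of degree $d-1\ge4$. The genus is at least three. The surface $S$ is rational, so the curve is not constant. The base points of the pencil give $(d-1)^2$ solutions. Thus Corollary \ref{degree} is optimal up to the value of the exponent. \qed
\end{example}

\section{Final Remarks}\label{final}

The exponent obtained here is effective but very large, and we have made no attempt to reduce it. For the fibrations of Section \ref{points} over an elliptic base one has $e\le5K^2$, and a much smaller order $m$ is enough in Proposition \ref{jets}.

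Theorem \ref{main} does not show that $S$ has finitely many rational curves, since the degree $N$ enters the extactic ideals. For the same reason Theorem \ref{mordell} stops short of the uniformity conjecture.

Our method also says nothing new when $h$ is small compared with $\gamma^2q$, which is the origin of the term $b(\gamma,q)$. We do not know whether this term can be taken to be polynomial in $q$.

\end{document}
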